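\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\slN}{\mathfrak{sl}_N}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Eigenvalues of surface group representations]{Local statistics of the eigenvalues of random surface group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choose a representation of a closed surface group of genus at least two in $SU(N)$ according to the Atiyah--Bott--Goldman measure. We prove that, as $N\to\infty$, the eigenvalues of the holonomy along any primitive closed curve follow the sine process on the scale of their mean spacing. The curve may have self-intersections and may fill the surface. Distinct curves give independent processes, and a $k$th power gives a superposition of $k$ independent sine processes. The proof derives an identity for the logarithmic derivative of the characteristic polynomial, and then shows that this identity forces the formula for averages of ratios that holds for Haar unitary matrices.
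\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 2021 Magee \cite{Ma1,Ma2} found the large $N$ behaviour of traces in a random unitary representation of the surface group
\[
\Gamma=\langle a_1,b_1,\dots,a_g,b_g\mid R\rangle,\qquad R=[a_1,b_1]\cdots[a_g,b_g],\qquad g\ge2 .
\]
The representation $\rho\in\Hom(\Gamma,SU(N))$ is chosen, up to conjugacy, according to the normalized symplectic volume of Atiyah, Bott \cite{AB} and Goldman \cite{Go}. Thus $\rho$ is a random flat connection on the surface, and $\rho(\gamma)$ is its holonomy along the closed curve $\gamma$. Magee's theorem states that
\begin{equation}\label{eq:magee}
\E\Tr\rho(\gamma)=O_\gamma(1)\qquad(\gamma\in\Gamma,\ \gamma\ne1).
\end{equation}
In particular the eigenvalues of $\rho(\gamma)$ become equidistributed on the unit circle. For related results on the Yang--Mills measure, see Dahlqvist and Lemoine \cite{DL}.

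These results concern arcs of fixed length. The spacing between neighbouring eigenvalues is of order $1/N$, and is governed by powers $\gamma^k$ with $k$ comparable to $N$, about which (\ref{eq:magee}) says nothing. For a Haar distributed unitary matrix, Dyson \cite{Dy} showed that the eigenvalues on this scale tend to the \emph{sine process}, whose $n$-point correlation function is
\[
\det_{n\times n}\frac{\sin\pi(x_j-x_k)}{\pi(x_j-x_k)} .
\]
The question we answer is whether the same is true of $\rho(\gamma)$.

For a simple closed curve the answer can be read off from the character expansions of two-dimensional gauge theory \cite{Wi}. For instance, the density of $\rho(a_1)$ with respect to Haar measure is proportional to $\sum_\tau|\ch_\tau|^2(\dim\tau)^{2-2g}$, summed over the irreducible representations of $SU(N)$, and this tends to $1$ in $L^1$. That calculation depends on cutting the surface along the curve. To our knowledge, no result on the scale of the mean spacing was known for a general curve. We treat all curves, using no information about $\rho(\gamma)$ beyond (\ref{eq:magee}).

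The proof has two parts. In Section \ref{sec:hol} we integrate by parts on the space of representations to obtain a loop equation on the scale $1/N$. In Section \ref{sec:rmt} we use the equation to compute averages of ratios of characteristic polynomials. As in Conrey and Snaith \cite{CS}, differentiating these averages gives the moments of the logarithmic derivative, and these determine the statistics of the zeros.

The deduction of universality from such identities goes back to Pastur and Shcherbina \cite{PS}, and a characterization of the sine process by its loop equations is due to Bourgade and Huang \cite{BH}. We need a version in which no moments are assumed to exist, so we include a proof. The ratio formula itself is well known for the classical ensembles \cite{FS,CFZ,BOS}; see \cite{CNN} for the limiting characteristic polynomial. Its relation with a flat heat equation appears in the supersymmetric method of Guhr \cite{Gu}. We take limits of logarithmic derivatives as random Herglotz functions, following Aizenman and Warzel \cite{AW}.

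\section{The eigenvalues of the holonomy}\label{sec:hol}

\subsection{Results}

For a unitary $N\times N$ matrix $W$ and an angle $\theta$, let $\Xi(W,\theta)$ be the set of real $x$, counted with multiplicity, for which $e^{i\theta+2\pi ix/N}$ is an eigenvalue of $W$. Configurations of points carry the vague topology. An element $\gamma\neq1$ of $\Gamma$ is \emph{primitive} if it is not a proper power. The genus and all group elements are fixed as $N\to\infty$.

\begin{theorem}\label{th:main}
Let $\gamma_1,\dots,\gamma_r\in\Gamma$ be primitive and let $\phi_1,\dots,\phi_r\in\R/2\pi\mathbb Z$. Suppose that for $l\ne l'$ either $\gamma_l$ is not conjugate to $\gamma_{l'}$, or else $\gamma_l=\gamma_{l'}$ and $\phi_l\ne\phi_{l'}$. Let $\theta=\theta_N$ be a random angle, independent of $\rho$, whose density is bounded uniformly in $N$. Then the point processes
\[
\Xi(\rho(\gamma_l),\theta+\phi_l),\qquad l=1,\dots,r,
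\]
converge jointly in distribution to $r$ independent sine processes.
\end{theorem}

The statistics are already visible in a single typical representation.

\begin{corollary}\label{co:powers}
Let $\gamma$ be primitive and $k\ge1$. Let $\mathcal S_k$ be the union of $k$ independent sine processes, each dilated by the factor $k$. For every bounded continuous function $f$ on configurations,
\begin{equation}\label{eq:quenched}
\frac1{2\pi}\int_0^{2\pi}f\big(\Xi(\rho(\gamma^k),\theta)\big)\,d\theta\longrightarrow\E f(\mathcal S_k)
\end{equation}
in probability. The empirical distribution of the spacings between consecutive eigenangles of $\rho(\gamma)$, multiplied by $N/2\pi$, converges in probability to the spacing distribution of the sine process.
\end{corollary}

Every non-trivial element of $\Gamma$ is of the form $\gamma^k$, so this covers all non-contractible closed curves. For curves that are non-zero in homology, the average over $\theta$ is unnecessary.

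\begin{corollary}\label{co:fixed}
If $\gamma$ is primitive and $\gamma\notin[\Gamma,\Gamma]$, then $\Xi(\rho(\gamma),\theta_0)$ converges in distribution to the sine process for every fixed $\theta_0$.
\end{corollary}

These are statements about convergence in distribution. We do not obtain a rate, nor convergence of the correlation functions at finite $N$.

\subsection{Traces and overlaps of eigenvectors}

We write $\tr=N^{-1}\Tr$, and $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, none of them normalized. The group $\Gamma$ is a torsion-free cocompact Fuchsian group. Hence its non-trivial conjugacy classes are infinite, roots in $\Gamma$ are unique, and the centralizer of a non-zero power of a primitive element $\gamma$ is $\langle\gamma\rangle$.

\begin{lemma}\label{le:overlap}
Let $\gamma,\gamma'$ be primitive and let $y\in\Gamma$. Let $(e_j)$ and $(e_j')$ be orthonormal eigenbases of $\rho(\gamma)$ and $\rho(\gamma')$, with eigenangles $\theta_j$ and $\theta'_j$.
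\begin{enumerate}
\item[(a)] If $y\ne1$, then $\E|\tr\rho(y)|^2\to0$.
\item[(b)] If $y\notin\langle\gamma\rangle$, then $\E\,N^{-1}\sum_j|\langle\rho(y)e_j,e_j\rangle|^2\to0$.
\item[(c)] If $\gamma'\ne y\gamma y^{-1}$, then the expectation of the probability measure
\[
\nu_y=\frac1N\sum_{i,j}|\langle\rho(y)e_j,e_i'\rangle|^2\,\delta_{\theta_i'-\theta_j}
\]
tends weakly to the uniform measure on the circle.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A$ is the average of $\rho$ over $K$ distinct elements of $\Gamma$, then (\ref{eq:magee}) gives $\E\tr A^*A\to1/K$. For (a) take $K$ distinct conjugates of $y$, so that $\tr A=\tr\rho(y)$. For (b) take the elements $\gamma^ky\gamma^{-k}$, $1\le k\le K$, so that $A$ and $\rho(y)$ have the same diagonal in the basis $(e_j)$. In both cases the quantity to be estimated is at most $\tr A^*A$, and $K$ is arbitrary.

The Fourier coefficients of $\nu_y$ are $\tr\rho(\gamma'^ky\gamma^{-k}y^{-1})$. For $k\ne0$ this group element is non-trivial, by uniqueness of roots, so (c) follows from (\ref{eq:magee}).
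\end{proof}

\subsection{Deformations of a representation}

Let $G=SU(N)$ and call the generators $x_1,\dots,x_{2g}$. We regard a point of $G^{2g}$ as a representation $\rho$ of the free group. Let
\[
Q_t=\sum_\tau e^{-tc_\tau}(\dim\tau)\ch_\tau
\]
be the heat kernel on $G$. Sengupta \cite{Se} proved that, for continuous conjugation invariant functions $f$ on $G^{2g}$,
\begin{equation}\label{eq:sengupta}
\E f=\lim_{t\to0}\frac{\int f(\rho)\,Q_t(\rho(R))\,d\rho}{\int Q_t(\rho(R))\,d\rho},
\end{equation}
where $d\rho$ is Haar measure. So we can integrate by parts along any vector field that leaves $\rho(R)$ unchanged. We now construct such fields.

A tangent vector $Y=(Y_j)\in\mathfrak{su}(N)^{2g}$ moves $\rho(x_j)$ to $e^{\epsilon Y_j}\rho(x_j)$. The derivative of $\rho(w)$, for a word $w$, is then $(D_wY)\rho(w)$, where
\[
D_wY=\sum_j\Ad(\partial_jw)Y_j .
\]
Here $\Ad(w)X=\rho(w)X\rho(w)^{-1}$, extended linearly to the group ring, and $\partial_j$ is the Fox derivative: $\partial_jx_i=\delta_{ij}$ and $\partial_j(uv)=\partial_ju+u\,\partial_jv$. We extend all operators and derivatives complex linearly to the space $\slN$ of traceless matrices, with its Hilbert--Schmidt inner product.

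Put $D=D_R$ and $\Delta=DD^*$. Each $\partial_jR$ is a difference $u_j-v_j$ of two words. With $r_j=u_jv_j^{-1}$ we therefore have
\begin{equation}\label{eq:M}
\Delta=8g(1-M),\qquad M=\frac12+\frac1{8g}\sum_{j=1}^{2g}\big(\Ad(r_j)+\Ad(r_j^{-1})\big).
\end{equation}
The operator $M$ is positive semidefinite, and is a convex combination of operators $\Ad(w)$.

\begin{lemma}\label{le:gap}
There are a constant $\kappa<1$ and smooth conjugation invariant functions $\chi=\chi_N:G^{2g}\to[0,1]$ such that $\E\chi\to1$ and $M\le\kappa$ on $\slN$ throughout the support of $\chi$. The derivative of $\chi$ in the direction $Y$ is $O(\|Y\|_2)$, uniformly in $N$.
\end{lemma}

\begin{proof}
Put $z_N=\sum_\tau(\dim\tau)^{-2}$. Guralnick, Larsen and Manack \cite{GLM} proved that $z_N\to1$. We use Frobenius' formula
\[
\iint\ch_\tau(C[A,B])\,dA\,dB=(\dim\tau)^{-2}\ch_\tau(C).
\]
It shows that the commutator of a Haar pair has a density whose squared $L^2$ norm is $z_N$. It also shows that integrating $Q_t(\rho(R))$ over the last $g-1$ pairs of generators leaves $q_t(\rho([a_1,b_1]))$, where $q_t=\sum_\tau e^{-tc_\tau}(\dim\tau)^{3-2g}\ch_\tau$. By the Cauchy--Schwarz inequality,
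\[
\iint|q_t([A,B])-1|\,dA\,dB\le\big(z_N(z_N-1)\big)^{1/2}\to0,
\]
uniformly in $t$. So the pair $(\rho(a_1),\rho(b_1))$ is within $o(1)$ of a Haar pair in total variation.

Hastings \cite{Ha} proved that for a Haar pair $A,B$, the average of the four conjugations by $A^{\pm1},B^{\pm1}$ has norm at most $\sqrt3/2+o(1)$ on $\slN$, with probability tending to $1$. Hence, with probability tending to $1$,
\[
\|X-\Ad(a_1)X\|_2^2+\|X-\Ad(b_1)X\|_2^2\ge\tfrac25\|X\|_2^2\qquad(X\in\slN).
\]
Now $r_1=a_1b_1^{-1}a_1^{-1}$ and $r_2=a_1b_1a_1b_1^{-1}a_1^{-1}$, so $a_1=r_1r_2r_1^{-1}$ and $b_1=a_1^{-1}r_1^{-1}a_1$. Since $\langle\Delta X,X\rangle=\sum_j\|X-\Ad(r_j)X\|_2^2$, it follows that $\Delta\ge4c$ on this event, for an absolute constant $c>0$.

The least eigenvalue of $\Delta$ is an invariant function with Lipschitz constant $O(1)$. Compose it with a Lipschitz function that vanishes on $[0,2c]$ and equals $1$ on $[3c,\infty)$. Convolving the result with a sufficiently narrow smooth central kernel on $G^{2g}$ gives $\chi$, with $\kappa=1-c/8g$.
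\end{proof}

Fix words representing the $\gamma_l$, and write $\gamma=\gamma_1$. Where $\Delta$ is invertible, $\Pi=1-D^*\Delta^{-1}D$ is the orthogonal projection onto $\ker D$. For $X\in\slN$ define
\[
V_X=\Pi D_\gamma^*X,\qquad T_l=D_{\gamma_l}\Pi D_\gamma^* .
\]
The field $V_X$ preserves $\rho(R)$, and $V_X\rho(\gamma_l)=(T_lX)\rho(\gamma_l)$. We extend $V$ and $T_l$ to all matrices by letting them vanish on scalars. Let $(E_\alpha)$ be an orthonormal basis of $\slN$ consisting of Hermitian matrices.

\begin{lemma}\label{le:div}
The divergence of $V_X$ with respect to Haar measure is $N\Tr(BX)$, where the traceless matrix $B=B(\rho)$ satisfies $\E[\chi\tr B^*B]\to0$.
\end{lemma}

\begin{proof}
The divergence is $\sum_{j,\alpha}\Tr\big(E_\alpha\,\partial_{j,\alpha}(V_X)_j\big)$, where $\partial_{j,\alpha}$ differentiates $\rho(x_j)$ in the direction $E_\alpha$. We have
\[
\partial_{j,\alpha}\Ad(w)X=[\Ad(\partial_jw)E_\alpha,\Ad(w)X],\qquad
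\partial_{j,\alpha}\Delta^{-1}=-\Delta^{-1}(\partial_{j,\alpha}\Delta)\Delta^{-1},
\]
the bracket now being the Lie bracket. So the divergence is a signed sum of a fixed number of terms
\[
\sum_\alpha\Tr\big(E_\alpha\,\mathcal A_1[\mathcal A_2E_\alpha,\mathcal A_3X]\big),
\]
in which each $\mathcal A_i$ is a fixed product of operators $\Ad(w)$ and $\Delta^{-1}$. The corresponding term of $B$ is $\mathcal A_3^*\beta(\mathcal A_1^*,\mathcal A_2)$, where
\[
\beta(\mathcal A,\mathcal A')=\frac1N\sum_\alpha[\mathcal AE_\alpha,\mathcal A'E_\alpha].
\]

For a unit vector $v$, the map $X\mapsto Xv$ has Hilbert--Schmidt norm at most $\sqrt N$. Hence $\sum_\alpha|(\mathcal AE_\alpha)v|^2\le N\|\mathcal A\|^2$. Our operators preserve Hermitian matrices, so the Cauchy--Schwarz inequality gives $\|\beta(\mathcal A,\mathcal A')\|\le2\|\mathcal A\|\|\mathcal A'\|$.

On the support of $\chi$ the series $\Delta^{-1}=(8g)^{-1}\sum_{k\ge0}M^k$ converges uniformly in norm. It is therefore enough to show that $\|\beta(\Ad(u),\Ad(v))\|\to0$ in mean square for fixed $u,v\in\Gamma$. From $\sum_\alpha E_\alpha AE_\alpha=(\Tr A)I-A/N$ we find
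\[
\beta(\Ad(u),\Ad(v))=\big(\tr\rho(u^{-1}v)\big)\rho(uv^{-1})-\big(\tr\rho(v^{-1}u)\big)\rho(vu^{-1}).
\]
This vanishes if $u=v$. Otherwise it tends to zero by Lemma \ref{le:overlap}(a).
\end{proof}

Truncating the series for $\Delta^{-1}$ at $k=n$, we obtain on $\slN$
\begin{equation}\label{eq:expand}
T_l=\sum_{y\in\Gamma}c_{l,n}(y)\Ad(y)+T_{l,n}.
\end{equation}
The sum is finite and its coefficients depend on neither $N$ nor $\rho$. The remainder $T_{l,n}$ is a fixed finite linear combination of series
\begin{equation}\label{eq:tail}
\sum_{k>n}\Ad(u)M^k\Ad(v),
\end{equation}
so $\|T_{l,n}\|\ll\kappa^n$ on the support of $\chi$. Only the powers of $\gamma$ will contribute to the limit, and we need to know that their total weight does not vanish.

\begin{lemma}\label{le:sigma}
The numbers $\sigma_n=\sum_{k\in\mathbb Z}c_{1,n}(\gamma^k)$ converge to a positive limit $\sigma$.
\end{lemma}

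\begin{proof}
In this proof only, replace $\Ad$ by the left regular representation $L$ on $\ell^2(\Gamma)$. The group $\langle r_1,r_2\rangle=\langle a_1,b_1\rangle$ is free of rank two, so $\|M\|<1$ by Kesten's theorem \cite{Ke}. Hence $\sum_yc_{1,n}(y)L(y)$ converges in norm to $\mathcal T=D_\gamma\Pi D_\gamma^*$.

Compressing to $\ell^2(\langle\gamma\rangle)$, we see that $\sum_kc_{1,n}(\gamma^k)e^{ikx}$ converges uniformly to a continuous function. Its value $\sigma$ at $x=0$ is the limit of its Fej\'er means. Since $D_{\gamma^K}=\sum_{0\le k<K}L(\gamma^k)D_\gamma$, this says that
\begin{equation}\label{eq:fejer}
\sigma=\lim_{K\to\infty}\frac1K\big\|\Pi D_{\gamma^K}^*\delta_1\big\|^2 .
\end{equation}

Let $\Gamma$ act cocompactly on the upper half-plane, with $\gamma z=e^\ell z$ and $\ell>0$. Let $\varphi(z)$ be $\log|z|$ truncated to the interval $[0,K\ell]$. Put $f(y)=\varphi(y^{-1}i)$ and $Y_j=L(x_j)f-f$, so that
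\[
Y_j(y)=\varphi(y^{-1}x_ji)-\varphi(y^{-1}i).
\]
The two points here are a bounded distance apart. The hyperbolic gradient of $\log|z|$ has length $\sin\arg z$, which changes by a bounded factor over bounded distances. In polar coordinates $z=ue^{i\vartheta}$ it follows that
\[
\|Y\|^2\ll\int_{-C\le\log u\le K\ell+C}\int_0^\pi\sin^2\vartheta\;\frac{d\vartheta\,du}{u\sin^2\vartheta}\ll K .
\]

The identity $\sum_j(\partial_jw)(x_j-1)=w-1$ gives $D_wY=L(w)f-f$ for every word $w$. Thus $DY=0$, and
\[
\langle Y,\Pi D_{\gamma^K}^*\delta_1\rangle=f(\gamma^{-K})-f(1)=K\ell .
\]
The Cauchy--Schwarz inequality and (\ref{eq:fejer}) now give $\sigma>0$.
\end{proof}

\subsection{The logarithmic derivative of the characteristic polynomial}\label{sec:log}

Let $W$ be unitary, with eigenvalues $\lambda_j=e^{i\theta_j}=e^{i\theta+2\pi i\xi_j/N}$. For $\zeta\in\C\setminus\R$ put
\[
z=e^{i\theta+2\pi i\zeta/N},\qquad H=H(\zeta)=\frac{W+z}{W-z},\qquad h_j=\frac{\lambda_j+z}{\lambda_j-z},\qquad m=\tr H .
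\]
The logarithmic derivative of $z^{-N/2}\det(W-z)$ with respect to $\zeta$ is
\begin{equation}\label{eq:s}
s(\zeta)=-i\pi m=\frac\pi N\sum_{j=1}^N\cot\frac{\pi(\zeta-\xi_j)}N .
\end{equation}
It belongs to the space $\mathcal H$ of functions
\begin{equation}\label{eq:herglotz}
s(\zeta)=a-b\zeta+\sum_{x\in\Xi}\Big(\frac1{\zeta-x}+\frac x{1+x^2}\Big),\qquad a\in\R,\quad b\ge0,
\end{equation}
where $\Xi$ is a configuration of real points with $\sum_{x\in\Xi}(1+x^2)^{-1}<\infty$. In (\ref{eq:s}) the configuration is $\Xi(W,\theta)$.

Give $\mathcal H$ the topology of locally uniform convergence on $\C\setminus\R$. We use three standard properties of Herglotz functions. The map $s\mapsto\Xi$ is continuous; the sets $\{|s(i)|\le C\}$ are compact; and $|s(\zeta)|\ll_{\zeta,\omega}|s(\omega)|$ for non-real $\zeta,\omega$.

As a function of $z$ in the unit disc, $m$ has positive real part and equals $1$ at the origin. The mean value property for $\Re\, m^{1/2}$ shows that the average of $|m|^{1/2}$ over $\theta$ is at most $\sqrt2$. So if $\theta$ is independent of $W$ and has bounded density, the laws of $s$ in $\mathcal H$ are tight, whatever the law of $W$.

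Fix a non-real $\zeta$. We have
\begin{equation}\label{eq:hbound}
|h_j|,\ |h_j\pm1|\ll\frac N{1+N|\theta_j-\theta|},
\end{equation}
where distances are measured on the circle. Also $\Re h_j=\frac14(1-|z|^2)|h_j+1|^2$ and $h_j-1=z\bar\lambda_j(h_j+1)$. Hence, on the set $\mathcal I$ of angles $\theta$ for which $|s(i)|\le C$,
\begin{equation}\label{eq:Hbound}
\|H\|_2\ll N,\qquad\|H^2-1\|_2\le\|H^2-1\|_1\ll N^2 .
\end{equation}

The next lemma takes the place of a local law. It is a form of Clark's isometry \cite{Cl}.

\begin{lemma}\label{le:clark}
Fix $\zeta$ with $\Im\zeta>0$. For every unitary $W$, every $f\in\C^N$ and every $N\times N$ matrix $K$,
\begin{align}
\int_{\mathcal I}\Big|\frac1N\sum_jf_j(h_j\pm1)\Big|^2d\theta&\ll\frac1N\sum_j|f_j|^2,\label{eq:clark1}\\
\int_{\mathcal I}\Big|\frac1{N^2}\sum_{i,j}K_{ij}(h_i-1)(h_j+1)\Big|\,d\theta&\ll\frac{\|K\|_1}N .\label{eq:clark2}
\end{align}
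\end{lemma}

\begin{proof}
On the unit disc put $k_j=N^{-1/2}(h_j+1)/(m+1)$ and $\Theta=(m-1)/(m+1)$. Summing the identity
\[
(h_j(z)+1)\overline{(h_j(w)+1)}=\frac{2\big(h_j(z)+\overline{h_j(w)}\big)}{1-z\bar w}
\]
over $j$ gives
\[
\sum_jk_j(z)\overline{k_j(w)}=\frac1{1-z\bar w}-\frac{\Theta(z)\overline{\Theta(w)}}{1-z\bar w}.
\]
The first kernel on the right is the reproducing kernel of the Hardy space, and the kernel subtracted from it is positive semidefinite. Therefore $f\mapsto\sum_jf_jk_j$ is a contraction from $\C^N$ to the Hardy space.

As $m$ is bounded on $\mathcal I$, this proves (\ref{eq:clark1}) with the plus sign. The other sign follows from $h_j-1=z\bar\lambda_j(h_j+1)$. For (\ref{eq:clark2}), use the singular value decomposition of $K$ and the Cauchy--Schwarz inequality.
\end{proof}

A \emph{test function} on $\mathcal H$ is a smooth compactly supported function $F$ of finitely many values $s(\omega_1),\dots,s(\omega_k)$, where $k\ge1$ and $\Im\omega_a>0$. Define
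\begin{equation}\label{eq:L}
\mathcal L_\zeta F=\big(s(\zeta)^2+\pi^2\big)F+\sum_\omega\frac{\partial F}{\partial s(\omega)}\,\frac{\partial}{\partial\omega}\,\frac{s(\zeta)-s(\omega)}{\zeta-\omega}.
\end{equation}
The sum runs over the $\omega_a$ and their conjugates, with $s(\bar\omega)=\overline{s(\omega)}$, and the derivatives of $F$ are Wirtinger derivatives. The function $\mathcal L_\zeta F$ is bounded and continuous on $\mathcal H$. We say that a random $s\in\mathcal H$ satisfies the \emph{loop equation} if
\begin{equation}\label{eq:loop}
\E\,\mathcal L_\zeta F(s)=0
\end{equation}
for all test functions $F$ and all $\zeta$ with $\Im\zeta>0$. By conjugation it then holds for $\Im\zeta<0$ as well.

\begin{proposition}\label{pr:loop}
In the setting of Theorem \ref{th:main}, let $s_l$ be the function (\ref{eq:s}) for the matrix $\rho(\gamma_l)$ and the angle $\theta+\phi_l$. For all test functions $F_1,\dots,F_r$ and all $\zeta$ with $\Im\zeta>0$,
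\[
\E\Big[\mathcal L_\zeta F_1(s_1)\prod_{l\ge2}F_l(s_l)\Big]\longrightarrow0 .
\]
\end{proposition}

\subsection{Contributions from the elements of the group}\label{sec:terms}

We now prove Proposition \ref{pr:loop}. Let $H_l(\omega)$ be the matrix $H$ belonging to $s_l(\omega)$. Put $W=\rho(\gamma)$, $H=H_1(\zeta)$ and $F=\prod_lF_l(s_l)$. On the support of $F$ all the $s_l(i)$ are bounded, so (\ref{eq:Hbound}) and Lemma \ref{le:clark} are available there.

Apply the divergence theorem to the field $\chi F\,V_H=\chi F\sum_\alpha\Tr(E_\alpha H)V_{E_\alpha}$, with the weight $Q_t(\rho(R))$. The field preserves the weight, and its divergence is continuous and conjugation invariant. So (\ref{eq:sengupta}) gives
\begin{equation}\label{eq:ibp}
\E\Big[F\,V_H\chi+\chi F\,N\Tr(BH)+\chi F\sum_\alpha\Tr(E_\alpha V_{E_\alpha}H)+\chi\,V_HF\Big]=0 .
\end{equation}
Multiply by $2\pi^2/N^2$ and call the four expectations $J_1,\dots,J_4$. In what follows $n$ is fixed, $o(1)$ refers to $N\to\infty$, and the constants in $O(\kappa^n)$ do not depend on $n$.

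\smallskip
\emph{The terms $J_1$ and $J_2$.} By Lemma \ref{le:gap} and (\ref{eq:Hbound}) we have $V_H\chi\ll N$ on the support of $F$, so $J_1=o(1)$. Since $B$ is traceless, $\tr(BH)=N^{-1}\sum_j\langle Be_j,e_j\rangle(h_j+1)$. So (\ref{eq:clark1}) and Lemma \ref{le:div} give $J_2=o(1)$.

\smallskip
\emph{The term $J_3$.} Differentiating the resolvent gives
\begin{equation}\label{eq:dH}
V_XH_l=-\tfrac12(H_l-1)(T_lX)(H_l+1).
\end{equation}
For an operator $\mathcal A$ on matrices, let $K(\mathcal A)$ be the $N\times N$ matrix with entries $\langle\mathcal A(e_ie_j^*),e_ie_j^*\rangle$. The sum over $\alpha$ in (\ref{eq:ibp}) is the trace of the operator $X\mapsto V_XH$. Computing it in the basis $(e_ie_j^*)$, we obtain
\begin{equation}\label{eq:J3}
J_3=-\pi^2\,\E\Big[\chi F\,\frac1{N^2}\sum_{i,j}K(T_1)_{ij}(h_i-1)(h_j+1)\Big].
\end{equation}

We insert (\ref{eq:expand}), with each term composed with $1-\mathcal J$, where $\mathcal JX=(\tr X)I$. Note that $\Ad(y)\mathcal J=\mathcal J$ and that $K(\mathcal J)=I/N$ has trace norm $1$. Also
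\[
K(\Ad(y))_{ij}=\langle\rho(y)e_i,e_i\rangle\,\overline{\langle\rho(y)e_j,e_j\rangle},
\]
so $K(\Ad(y))$ is positive semidefinite. If $y\notin\langle\gamma\rangle$, its expected trace norm is $o(N)$ by Lemma \ref{le:overlap}(b). By (\ref{eq:clark2}), these terms and the finitely many terms $\mathcal J$ contribute $o(1)$.

Next let $\mathcal A=\Ad(u)M^k\Ad(v)$ be a term of (\ref{eq:tail}). It is a convex combination of operators $\Ad(y)$, so $K(\mathcal A)$ is positive semidefinite. On the support of $\chi$, the entries of $K(\mathcal A)-K(\mathcal J)$ are at most $\kappa^k$ in modulus. In particular $\Tr K(\mathcal A)\le N\kappa^k+1$, and therefore
\[
\|K(\mathcal A(1-\mathcal J))\|_1\le\min\big(N\kappa^k+2,\ N^2\kappa^k\big).
\]
The sum of these bounds over $k>n$ is $O(N\kappa^n+\log N)$. So the remainder $T_{1,n}$ contributes $O(\kappa^n)+o(1)$.

Finally let $y=\gamma^k$, so that $K(\Ad(y))_{ij}=(\lambda_i/\lambda_j)^k$. We have
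\[
\big((\lambda_i/\lambda_j)^k-1\big)(h_i-1)(h_j+1)=p(\lambda_i/\lambda_j)(h_i-h_j),\qquad p(x)=\frac{2(x^k-1)}{1-x},
\]
and $p$ is a Laurent polynomial. The normalized double sum in (\ref{eq:J3}) is thus $m^2-1$, plus a fixed linear combination of the expressions
\[
\tr(W^qH)\tr(W^{-q})-\tr(W^q)\tr(W^{-q}H),\qquad q\ne0 .
\]
Here $\tr(W^qH)=z^qm+O_q(1)$ is bounded on the support of $F$, and $\tr W^q\to0$ in mean square. Since $s_1(\zeta)=-i\pi m$, we conclude that
\begin{equation}\label{eq:J3final}
J_3=\sigma_n\,\E\big[(s_1(\zeta)^2+\pi^2)F\big]+O(\kappa^n)+o(1).
\end{equation}

\smallskip
\emph{The term $J_4$.} By the chain rule and (\ref{eq:dH}), this is a finite sum of expectations of
\begin{equation}\label{eq:J4}
\chi\,\frac{\partial F}{\partial s_l(\omega)}\cdot\frac{i\pi^3}{N^3}\Tr\big((H_l(\omega)^2-1)\,T_lH\big).
\end{equation}
Insert (\ref{eq:expand}) again. By (\ref{eq:Hbound}), the remainder contributes $O(\kappa^n)$ and the terms $\mathcal J$ contribute $o(1)$.

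For a term $\Ad(y)$ we use (\ref{eq:hbound}) and the elementary bound
\[
\int_0^{2\pi}\frac{d\theta}{(1+N|a-\theta|)^2(1+N|b-\theta|)}\ll\frac1{N(1+N|a-b|)} .
\]
They show that its contribution is
\begin{equation}\label{eq:nu}
\ll\E\int\frac{d\nu_y(x)}{1+N|x-(\phi_l-\phi_1)|},
\end{equation}
with $\nu_y$ as in Lemma \ref{le:overlap} for $\gamma'=\gamma_l$. If $\gamma_l\ne y\gamma y^{-1}$, this is $o(1)$ by part (c) of that lemma. Otherwise the hypothesis of Theorem \ref{th:main} forces $\gamma_l=\gamma$. Then $y\in\langle\gamma\rangle$ and $\nu_y=\delta_0$. If moreover $l\ne1$, then $\phi_l\ne\phi_1$, and (\ref{eq:nu}) is again $o(1)$.

There remain the terms with $l=1$ and $y\in\langle\gamma\rangle$. For these $\Ad(y)H=H$, and their coefficients add up to $\sigma_n$. Write $v_j(\zeta)$ for the $j$th summand $\frac\pi N\cot\frac{\pi(\zeta-\xi_j)}N$ of $s_1(\zeta)$. The addition formula for the cotangent gives
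\begin{align*}
\frac{i\pi^3}{N^3}\Tr\big((H_1(\omega)^2-1)H\big)&=-\sum_jv_j'(\omega)v_j(\zeta)\\
&=\frac\partial{\partial\omega}\Big(\frac\pi N\cot\frac{\pi(\zeta-\omega)}N\,\big(s_1(\zeta)-s_1(\omega)\big)\Big).
\end{align*}
On the support of $F$ this differs by $o(1)$ from the derivative of the difference quotient in (\ref{eq:L}).

Adding the four terms, we arrive at
\[
\sigma_n\,\E\Big[\mathcal L_\zeta F_1(s_1)\prod_{l\ge2}F_l(s_l)\Big]=O(\kappa^n)+o(1).
\]
Let $N\to\infty$ and then $n\to\infty$. Since $\sigma>0$, Proposition \ref{pr:loop} follows. \qed

\subsection{Retrieving the sine process}

We use Theorem \ref{th:unique} below: the loop equation has exactly one solution in law, and its poles form the sine process.

\begin{proof}[Proof of Theorem \ref{th:main}]
The laws of $(s_1,\dots,s_r)$ are tight. Consider a subsequential limit. Let $F_2,\dots,F_r$ be non-negative test functions such that $\prod_{l\ge2}F_l(s_l)$ has positive mean, and weight the limit law by this product. By Proposition \ref{pr:loop}, $s_1$ satisfies the loop equation under the normalized weighted measure. Its law is therefore the one in Theorem \ref{th:unique}, whatever the weight. So $s_1$ has that law and is independent of $(s_2,\dots,s_r)$.

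The same argument applies to every index. Continuity of the map $s\mapsto\Xi$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:powers}]
The configuration $\Xi(W^k,k\theta)$ is the dilation by $k$ of the union of the configurations $\Xi(W,\theta+2\pi j/k)$, $0\le j<k$. So Theorem \ref{th:main}, with $\theta$ uniform, shows that the left side of (\ref{eq:quenched}) has mean tending to $\E f(\mathcal S_k)$. For its second moment, apply the theorem with the $2k$ shifts $2\pi j/k$ and $\phi+2\pi j/k$, which are distinct for almost every $\phi$, and integrate over $\phi$. The limit is $(\E f(\mathcal S_k))^2$. This proves (\ref{eq:quenched}).

The same argument applies with $k=1$ when $f$ is the indicator that $[0,x]$ contains no point, as this function is almost surely continuous at the limit. If $d_1,\dots,d_N$ are the normalized spacings, it gives
\[
\frac1N\sum_j(d_j-x)_+\longrightarrow\mathbb P\big(\mathcal S_1\cap[0,x]=\emptyset\big)
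\]
in probability. Both sides are convex in $x$ and the right side is differentiable, so the derivatives converge too. This is the statement about spacings.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:fixed}]
Choose a homomorphism $e:\Gamma\to\mathbb Z$ with $e(\gamma)=d\ne0$. Multiplying $\rho$ by the central character $\exp(2\pi ie(\cdot)/N)$ preserves the measure, by (\ref{eq:sengupta}), and rotates the spectrum of $\rho(\gamma)$ by $2\pi d/N$.

Fix $0<\epsilon<1$ and put $\theta=\theta_0+2\pi(dj+\epsilon u)/N$, with $j$ uniform on $\{1,\dots,N\}$ and $u$ uniform on $[0,1]$. The density of $\theta$ is $O(|d|/\epsilon)$. By Theorem \ref{th:main} and the rotation invariance, $\Xi(\rho(\gamma),\theta_0)$ translated by $-\epsilon u$ tends to the sine process. Hence $\Xi(\rho(\gamma),\theta_0)$ is tight, and letting $\epsilon\to0$ identifies each of its limits.
\end{proof}

\section{Random Matrix Theory}\label{sec:rmt}

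This section does not involve the surface group. Every $s\in\mathcal H$ is of the form $Z'/Z$, where $Z$ is a real entire function with real zeros, unique up to a constant factor. We think of $Z$ as a characteristic polynomial of infinite degree.

\begin{theorem}\label{th:unique}
Suppose that $s$ satisfies the loop equation (\ref{eq:loop}). Let $\omega_1,\dots,\omega_n$ be non-real and put $\epsilon_j=\operatorname{sgn}\Im\omega_j$. Then, as meromorphic functions of $\zeta_1,\dots,\zeta_n\in\C$,
\begin{equation}\label{eq:ratios}
\det_{n\times n}\Big(\frac1{\zeta_k-\omega_j}\Big)\;\E\prod_{j=1}^n\frac{Z(\zeta_j)}{Z(\omega_j)}
=\det_{n\times n}\Big(\frac{e^{-i\pi\epsilon_j(\zeta_k-\omega_j)}}{\zeta_k-\omega_j}\Big).
\end{equation}
Exactly one law on $\mathcal H$ satisfies the loop equation, and under it the zeros of $Z$ form the sine process.
\end{theorem}

\subsection{Moments of the logarithmic derivative}

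Assume that $s$ satisfies (\ref{eq:loop}). We first show that the average in (\ref{eq:ratios}) exists.

\begin{lemma}\label{le:moments}
If $\eta=\Im\zeta>0$ and $k\ge1$, then
\[
\big(\E|s(\zeta)+i\pi|^{2k}\big)^{1/2k}\le C\sqrt k/\eta,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Write $s=s(\zeta)$, $P=s^2+\pi^2$ and $p=|P|$. By (\ref{eq:herglotz}),
\[
\frac\partial{\partial\omega}\frac{s(\zeta)-s(\omega)}{\zeta-\omega}=\sum_{x\in\Xi}\frac1{(\zeta-x)(\omega-x)^2},
\]
and for $\omega=\zeta$ or $\bar\zeta$ this is at most $|s|/\eta^2$ in modulus. Take $F=\bar P\,\psi(p^2)$ in (\ref{eq:loop}), with $\psi\ge0$ smooth and compactly supported. Since $|s|^2\le p+\pi^2$, we get
\begin{equation}\label{eq:psi}
\E\,p^2\psi(p^2)\le\frac2{\eta^2}\,\E\,(p+\pi^2)\big(\psi(p^2)+2p^2|\psi'(p^2)|\big).
\end{equation}

This extends by truncation to $\psi(u)=u^k(1+u/U)^{-k-1}$, for integers $k\ge0$, because $u\psi(u)$ is bounded and $u|\psi'(u)|\le(k+1)\psi(u)$. With $b=2(2k+3)/\eta^2$, the right side of (\ref{eq:psi}) is at most $b\,\E\,(p+\pi^2)\psi(p^2)$. Using $bp\le\frac12p^2+\frac12b^2$ and then letting $U\to\infty$, we find
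\[
\E\,p^{2k+2}\le(b^2+2\pi^2b)\,\E\,p^{2k}.
\]
Hence $(\E p^{2k})^{1/2k}\ll\sqrt k/\eta+k/\eta^2$. Finally $\Im s\le0$, so $|s-i\pi|\ge\max(\pi,|s+i\pi|)$. Therefore $|s+i\pi|\le\min(p/\pi,\sqrt p)$. Use the first bound when $k\le\eta^2$ and the second otherwise.
\end{proof}

For $\zeta,\omega$ in the upper half-plane we have
\[
\frac{Z(\zeta)}{Z(\omega)}=e^{-i\pi(\zeta-\omega)}\exp\int_\omega^\zeta\big(s(u)+i\pi\big)\,du .
\]
Integrate along the hyperbolic geodesic, of length $d$ say. By the lemma, the $L^{2k}$ norm of the integral is at most $Cd\sqrt k$ for all $k$, so the integral is sub-Gaussian on the scale $d$. Moreover $|Z(x+iy)|$ is an increasing function of $|y|$. H\"older's inequality now gives, for all $\zeta_j\in\C$ and $\omega_j\notin\R$,
\begin{equation}\label{eq:growth}
\E\prod_{j=1}^n\Big|\frac{Z(\zeta_j)}{Z(\omega_j)}\Big|\ll_n\exp\sum_{j=1}^n\Big(\pi|\Im\zeta_j|-\pi|\Im\omega_j|+C_nd_j^2\Big).
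\end{equation}
Here $d_j$ is the hyperbolic distance from $\Re\zeta_j+i\max(|\Im\zeta_j|,1)$ to $\Re\omega_j+i|\Im\omega_j|$. In particular the average $\mathcal R$ of
\[
\Psi=\prod_{j=1}^n Z(\zeta_j)/Z(\omega_j)
\]
is holomorphic on $\C^n\times(\C\setminus\R)^n$.

\subsection{The ratios formula via the loop equation}

Suppose first that the $2n$ points are distinct and that $\zeta_j$ lies in the same half-plane as $\omega_j$. List the points as $u_1,\dots,u_{2n}$, with charges $q_a=1$ for the $\zeta_j$ and $q_a=-1$ for the $\omega_j$.

By Lemma \ref{le:moments}, equation (\ref{eq:loop}) extends to smooth $F$ which, with their first derivatives, grow at most exponentially. Apply it to the exponential of a Riemann sum for $\sum_j\int_{\omega_j}^{\zeta_j}s$ and pass to the limit. The lemma supplies the uniform integrability. The result is
\[
\E\,\Psi\Big(s(\zeta)^2+\pi^2+\sum_bq_b\,\frac{s(\zeta)-s(u_b)}{\zeta-u_b}\Big)=0 .
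\]
We have $\partial_a\Psi=q_as(u_a)\Psi$ and $\partial_a^2\Psi=(s(u_a)^2+q_as'(u_a))\Psi$. So setting $\zeta=u_a$ gives
\[
\Big(\partial_a^2+\pi^2+\sum_{b\ne a}\frac{q_aq_b\partial_a-\partial_b}{u_a-u_b}\Big)\mathcal R=0 .
\]
Multiply by $q_a$ and sum over $a$. Since $\sum q_a=0$,
\begin{equation}\label{eq:pde}
\Big(\sum_aq_a\partial_a^2+2\sum_a\sum_{b\ne a}\frac{q_b}{u_a-u_b}\,\partial_a\Big)\mathcal R=0 .
\end{equation}

Let $\square=\sum_j(\partial_{\zeta_j}^2-\partial_{\omega_j}^2)$. This operator annihilates any determinant whose $(k,j)$ entry is a function of $\zeta_k-\omega_j$. In particular it annihilates the right side of (\ref{eq:ratios}), and also the Cauchy determinant
\[
\mathcal D=\det\Big(\frac1{\zeta_k-\omega_j}\Big)=\pm\prod_{a<b}(u_a-u_b)^{q_aq_b}.
\]
Equation (\ref{eq:pde}) therefore says that $\square(\mathcal D\mathcal R)=0$. By analytic continuation this holds for all $\zeta_j$.

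We prove (\ref{eq:ratios}) by induction on $n$, the case $n=0$ being trivial. Let $\Lambda(\zeta,\omega)$ be the difference of its two sides. Since
\[
\mathcal D\mathcal R=\E\det\Big(\frac{Z(\zeta_k)}{Z(\omega_j)(\zeta_k-\omega_j)}\Big),
\]
the residues of the two sides along $\zeta_k=\omega_j$ agree by the induction hypothesis. So $\Lambda$ is holomorphic on $\C^n\times(\C\setminus\R)^n$, and $\square\Lambda=0$. Where the $\omega_j$ stay away from the real axis, (\ref{eq:growth}) shows that $\Lambda\prod_{j,k}(\zeta_k-\omega_j)$ grows at most exponentially. By Cauchy's formula the same is true of $\Lambda$ and its derivatives.

Fix $\zeta$ and $\omega$. Let $X,Y\in\R^n$ have independent centred Gaussian coordinates of variance $t$. The average of $\Lambda(\zeta+iX,\omega+Y)$ does not depend on $t$, because its derivative is the average of $-\frac12\square\Lambda$. It therefore equals $\Lambda(\zeta,\omega)$. Shift the contour in $Y_j$ by $i\pi t\epsilon_j$, away from the real axis. This multiplies the modulus of each Gaussian density by $e^{\pi^2t/2}$, so
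\[
|\Lambda(\zeta,\omega)|\le e^{n\pi^2t/2}\,\E_{X,Y}\big|\Lambda(\zeta+iX,\ \omega+Y+i\pi t\epsilon)\big| .
\]

Expand the determinants and apply (\ref{eq:growth}). Apart from the terms involving $d_j$, the exponential factor is $O(e^{-n\pi^2t}\prod_je^{\pi|X_j|})$, for both sides of (\ref{eq:ratios}). We bound $e^{\pi|X_j|}$ by $e^{\pi X_j}+e^{-\pi X_j}$. The factor $e^{\pm\pi X_j}$ moves the mean of $X_j$ to $\pm\pi t$ and contributes $e^{\pi^2t/2}$. The powers of $e^{\pi^2t}$ cancel, and we are left with
\begin{equation}\label{eq:last}
|\Lambda(\zeta,\omega)|\ll\sum_{\pm}\ \sum_{\tau\in S_n}\E_{X,Y}\Big[e^{C_n\sum_jd_j^2}\prod_{j=1}^n\frac1{|\tilde\zeta_{\tau(j)}-\tilde\omega_j|}\Big].
\end{equation}
Here $\tilde\zeta_j=\zeta_j\pm i\pi t+iX_j$ and $\tilde\omega_j=\omega_j+i\pi t\epsilon_j+Y_j$. The first sum is over the $2^n$ choices of sign, and $d_j$ is formed from $\tilde\zeta_j$ and $\tilde\omega_j$.

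Let $t\to\infty$. If $|X_j|,|Y_j|\le t$ then $d_j=O(1)$, and in any case $d_j\ll\log(t+|X_j|+|Y_j|)$. So all moments of the exponential in (\ref{eq:last}) stay bounded. For each $\tau$, the $n$ differences $\tilde\zeta_{\tau(j)}-\tilde\omega_j$ are independent planar Gaussian variables with density at most $1/2\pi t$. Their reciprocals therefore have $L^{3/2}$ norm $O(t^{-1/2})$. By H\"older's inequality, (\ref{eq:last}) is $O(t^{-n/2})$. Hence $\Lambda=0$, which proves (\ref{eq:ratios}).

\subsection{Comparison with Haar measure}

Formula (\ref{eq:ratios}) determines $\mathcal R$. Differentiating $\mathcal R$ once in each $\zeta_j$ and setting $\zeta_j=\omega_j$ gives $\E\,s(\omega_1)\cdots s(\omega_n)$. The $\omega_j$ may lie in either half-plane and may coincide, so all mixed moments of the values of $s$ and their conjugates are determined. By Lemma \ref{le:moments}, these moments determine the law of $s$. Thus the loop equation has at most one solution.

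Now let $W$ be Haar distributed in $U(N)$ and let $\theta$ be uniform. The calculation of Section \ref{sec:terms} applies with the divergence-free fields $V_XW=XW$, where $X$ ranges over all matrices. In this case $\chi=1$, $B=0$ and $T_1$ is the identity, so only the main terms occur. The functions (\ref{eq:s}) are tight, and each of their limits satisfies the loop equation. By Dyson's theorem \cite{Dy}, the poles of such a limit form the sine process. This completes the proof of Theorem \ref{th:unique}. \qed

\end{document}
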